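\documentclass[oneside,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\numberwithin{table}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Alt}{{\textstyle\bigwedge}}
\DeclareMathOperator{\Span}{span}

\title[Multiplications versus divisions]{Multiplications versus divisions in long Gaussian integer multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Toom--Cook-$k$ multiplies two polynomials with $k$ coefficients using $2k-1$ multiplications. Spiizer and Steiner showed that over the Gaussian integers it also needs $2k-7$ non-trivial divisions. We extend this barrier to all algorithms. With $r$ multiplications and $d$ non-trivial divisions, one always has $r+d\ge 4k-O(k/\log k)$, and the constant $4$ is optimal. For $r\le 3k-4$, we prove a finer trade-off, which contains their bound and gives $r+d\ge 4k-58$. The latter is attained for every $k\ge 93$.

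The same argument shows that multiplying two polynomials of degree $n$ over any fixed finite field takes at least $4n-o(n)$ multiplications. This improves the bound $3.52n$ of Brown and Dobkin for $\F_2$ and the bound $(3+\Theta(q^{-3}))n$ of Kaminski for $\F_q$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A standard way to multiply long integers is to cut each into $k$ pieces and to multiply the two resulting polynomials. Two costs of this polynomial step have received particular attention:
\begin{enumerate}[label=(\roman*)]
\item the number $r$ of multiplications, which determines the exponent $\log_k r$ of the recursion; and
\item the number $d$ of non-trivial divisions, that is, divisions by constants with an odd prime factor.
\end{enumerate}
Toom--Cook-$k$ attains the minimum $r=2k-1$. Bodrato and Zanoni \cite{BZ07} conjectured that it needs $2k-5$ non-trivial divisions over $\Z$, and Nissim, Schwartz, and Spiizer \cite{NSS26} proved this. Spiizer and Steiner \cite{SS26} moved the computation to $\Z[i]$. Their main theorem \cite[Thm.~1.1]{SS26} says that Gaussian Toom--Cook-$k$ needs $2k-7$ non-trivial divisions and $2k-4$ divisions by non-units.

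These results concern evaluation and interpolation at $2k-1$ points. Every circuit with exactly $2k-1$ multiplications is essentially of that kind, see Spiizer \cite{Spi26}. However, the results give no information once a single further multiplication is allowed.

\subsection{Gaussian integer multiplication}

We consider arbitrary straight-line programs for the product of two polynomials with $k$ coefficients, and call them \emph{algorithms of order $k$}. They need not be bilinear or based on interpolation; see \S\ref{sec:model} for the definition.

\begin{theorem}\label{thm:main}
Suppose that an algorithm of order $k\ge2$ over $\Z[i]$ uses $r=2k-1+e$ multiplications and $d$ non-trivial divisions.
\begin{enumerate}[label=(\alph*)]
\item Whatever the value of $r$, we have, as $k\to\infty$,
\[
r+d\ge 4k-(2+o(1))\frac{k}{\log_5 k}.
\]
\item If $r\le 3k-4$, then
\begin{equation}\label{eq:main}
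d\ge 2k-1-\min\bigl\{2e+6,\ \lfloor 3e/2\rfloor+11,\ e+56\bigr\}.
\end{equation}
In particular, $r+d\ge 4k-58$.
\item Conversely, if $0\le e\le 102$ and the right-hand side of \eqref{eq:main} is positive, then some algorithm with $2k-1+e$ multiplications uses at most that many non-trivial divisions.
\end{enumerate}
If $d$ counts all divisions by non-units instead, the same statements hold with $\log_2k$ in (a), with $\min\{2e+3,e+4\}$ and $4k-6$ in (b), and with $e\le4$ in (c).
\end{theorem}

The case $e=0$ of (b) is the theorem of Spiizer and Steiner. Since Gaussian Toom--Cook achieves $r+d=4k-8$ for $k\ge4$ \cite[\S6.4]{SS26}, part (a) shows that its value of $r+d$ is asymptotically optimal among all algorithms.

\subsection{Finite fields}

Let $M_q(n)$ be the least number of products of two linear forms over $\F_q$ whose span contains all coefficients of the product of two polynomials of degree $n$. This is the number of non-scalar multiplications needed by a division-free straight-line program \cite{Str73}. It is at most the bilinear complexity, so our lower bounds apply to tensor rank as well.

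Brown and Dobkin \cite{BD80} obtained the asymptotic lower bound $3.52n$ over $\F_2$ from bounds on codes. For bilinear algorithms over $\F_q$, Kaminski and Bshouty \cite{KB89} proved the lower bound $3n-o(n)$, and the exact value $3n+1-\lfloor q/2\rfloor$ for $q/2<n\le q+1$. The lower bound was extended to straight-line programs in \cite{BK06}. Kaminski \cite{Kam05} raised the constant for bilinear algorithms to $3+(q-1)^2/(q^5+(q-1)^3)$. Table~\ref{tab:fields} compares these constants with ours.

\begin{theorem}\label{thm:fields}
Let $q$ be a prime power.
\begin{enumerate}[label=(\alph*)]
\item We have $M_q(n)\ge 4n-(2+o(1))\,n/\log_q n$ as $n\to\infty$.
\item We have $M_q(n)\ge 3n+1-\lfloor q/2\rfloor$ for all $n\ge1$, with equality for $q/2<n\le q^2/2$.
\end{enumerate}
\end{theorem}

\begin{table}[htbp]
\centering
\begin{tabular}{c||c|c|c|c}
\textbf{Field} & \cite{BD80} & \cite{KB89,BK06} & \cite{Kam05} & [Here]\\ \hline\hline
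$\F_2$ & $3.52$ & $3$ & $3.030$ & $\boldsymbol4$\\ \hline
$\F_3$ & --- & $3$ & $3.015$ & $\boldsymbol4$\\ \hline
$\F_5$ & --- & $3$ & $3.005$ & $\boldsymbol4$
\end{tabular}
\medskip
\caption{Leading coefficient of lower bounds on the number of multiplications for the product of two polynomials of degree $n$.}\label{tab:fields}
\end{table}

No constant larger than $4$ holds for all finite fields. Indeed, for square $q\ge49$, multiplying in $\F_{q^{2n+1}}$ by the Chudnovsky--Chudnovsky method gives $M_q(n)\le 4\bigl(1+\frac1{\sqrt q-2}\bigr)n+o(n)$, see \cite{Ran12}. Part (b) also settles a small case. Wang \cite{Wan26} recently proved by computer that the bilinear complexity for $q=3$, $n=5$ is at least $14$. We obtain $15$, which matches the known upper bound \cite{BDEZ12}.

\subsection{Our contributions}

The proofs rest on three ingredients.
\begin{itemize}
\item \textbf{Selecting few Hankel forms:} As in \cite{KB89}, we put the algorithm in echelon form and keep $o(k)$ of its rows. We select the rows so as to control their common annihilators in degree $2k-o(k)$. This is the only place where the asymptotic bound uses that the field is finite.
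\item \textbf{An exact rank formula:} We compute the rank of the Koszul flattening of an arbitrary space of Hankel forms from the splitting type of one vector bundle on the projective line. Koszul flattenings are due to Landsberg and Ottaviani \cite{LO15}. Landsberg combined them with substitution \cite{Lan14} and applied them to Toeplitz tensors \cite{Lan15}. Bundles on the projective line also appear in Li's estimates for Koszul matrices of Hankel tensors \cite{Li26}.
\item \textbf{A structure theorem for $r\le3k-4$:} We show that such an algorithm splits into blocks, and that the most efficient blocks compute products modulo pairwise coprime polynomials. The induction follows an ear decomposition of a matroid, a device used for tensors by Lovitz and Petrov \cite{LP23}.
\end{itemize}

\subsection{Overview}

Section~\ref{sec:prelim} sets up the model and reduces the problem to a finite field. Sections~\ref{sec:any} and~\ref{sec:few} prove the asymptotic and the exact bound there. Section~\ref{sec:div} deduces Theorems~\ref{thm:main} and~\ref{thm:fields} and constructs the matching algorithms. Section~\ref{sec:disc} lists what remains open.

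\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}

Let $F$ be a field and $P_n$ the space of forms of degree $n$ in $F[X,Y]$. The inputs are pairs $z=(a,b)$ in $\cX=P_{k-1}\oplus P_{k-1}$. We identify a functional $H\in\cH=P_{2k-2}^*$ with the quadratic form $z\mapsto H(ab)$ and call it a \emph{Hankel form}. Thus $\cH$ is the span of the $2k-1$ coefficients of $ab$.

A \emph{product} is a quadratic form on $\cX$ together with a factorisation into two linear forms, its \emph{factors}. A \emph{system} is a linearly independent set $Z$ of products. We put
\[
T(Z)=\cH\cap\Span Z,\qquad t(Z)=\dim T(Z),\qquad e(Z)=|Z|-t(Z).
\]
The number $e(Z)$ is the dimension of $\Span Z$ modulo $\cH$, so it is monotone in $Z$. Finally, $y_+=\max\{y,0\}$.

\subsection{Computational model}\label{sec:model}

Let $A$ be a principal ideal domain with fraction field $K$. An \emph{algorithm of order $k$ over $A$} is a finite sequence of polynomials over $K$ in the $2k$ coefficients of $a$ and $b$. It starts with $1$ and these variables, and it contains every coefficient of $ab$. Each further term is obtained from earlier terms $u,v$ as
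\begin{enumerate}[label=(\roman*)]
\item a linear combination $\alpha u+\beta v$ with $\alpha,\beta\in A$;
\item a \emph{division} $u/\alpha$ with $\alpha\in A\setminus\{0\}$; or
\item a \emph{multiplication} $uv$, where $u$ and $v$ have coefficients in $A$.
\end{enumerate}
The condition in (iii) ensures that the recursive calls receive integers. The model contains that of \cite[\S6.1]{SS26}. For a prime $p\in A$, let $d_p$ be the number of divisions with $p\mid\alpha$. Over $\Z[i]$, a division is \emph{non-trivial} if $\alpha$ is not a unit times a power of $1+i$.

\subsection{Reduction modulo a prime}

The next lemma combines Strassen's homogenisation \cite{Str73} with the lattice argument of \cite{NSS26,SS26}.

\begin{lemma}\label{lem:reduce}
Given an algorithm of order $k$ over $A$ with $r$ multiplications and a prime $p\in A$, there is a system $Z$ over $F=A/pA$ with
\[
e(Z)\le r-(2k-1)\qquad\text{and}\qquad t(Z)\ge 2k-1-d_p.
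\]
\end{lemma}

\begin{proof}
Replace $A$ by its localisation at $p$. Let $\mathcal Q$ be the module of quadratic forms with coefficients in $A$. The coefficients of $ab$ span a direct summand $\Lambda\subseteq\mathcal Q$, whose reduction is $\cH$.

Write $u_j$ for the part of degree $j$ of a polynomial $u$. Let $\Lambda_0\subseteq\mathcal Q$ be spanned by the $r$ products $u_1v_1$, one for each multiplication $uv$. Let $\Lambda_1$ be spanned by $\Lambda_0$ and the quadratic parts of the results of the $d_p$ divisions by multiples of $p$. In a multiplication, we have $(uv)_2=u_1v_1+u_0v_2+v_0u_2$ with $u_0,v_0\in A$. By induction, the quadratic part of every term lies in $\Lambda_1\cap K\Lambda_0$. Hence so does $\Lambda$.

The module $\Lambda/(\Lambda\cap\Lambda_0)$ embeds in $\Lambda_1/\Lambda_0$. As $A$ is principal, it is generated by $d_p$ elements. Thus, the image of $\Lambda\cap\Lambda_0$ in $\cH$ has codimension at most $d_p$. Let $Z$ be a maximal independent subset of the reductions of the products $u_1v_1$. Then $t(Z)\ge2k-1-d_p$. The free module $\mathcal Q\cap K\Lambda_0$ has rank at most $r$ and contains $\Lambda_0+\Lambda$. Therefore $2k-1+e(Z)=\dim(\cH+\Span Z)\le r$.
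\end{proof}

\section{Systems of any size}\label{sec:any}

The aim of this section is the following bound.

\begin{theorem}\label{thm:any}
Let $h\ge1$ be an integer such that $L=\sum_{j=1}^h(q^j+1)$ is at most $2k-2$. Then every system $Z$ over $\F_q$ satisfies
\[
t(Z)\le e(Z)+\frac{2k}{h+1}+\sqrt{2k(L+1)}-2.
\]
\end{theorem}

It follows from two propositions. For a subspace $T\subseteq\cH$ and $0\le L\le 2k-2$, put
\[
I_L(T)=\{G\in P_{2k-2-L} : H(GP_L)=0\text{ for all }H\in T\}.
\]

\begin{prop}\label{prop:select}
Let $F=\F_q$, let $h$ and $L$ be as in Theorem~\ref{thm:any}, and let $H_1,\dots,H_t\in\cH$ be linearly independent. There is a set $J$ of at most $\frac{2k}{h+1}-1$ indices such that $T_J=\Span\{H_j:j\in J\}$ satisfies $\dim I_L(T_J)\le 2k-1-t$.
\end{prop}

\begin{prop}\label{prop:koszul}
Let $F$ be any field and $0\le L\le2k-2$. If a subspace $T\subseteq\cH$ lies in the span of $n$ products, then
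\[
n\ge 2k-\dim I_L(T)-\sqrt{2k(L+1)}.
\]
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:any}]
Write $t=t(Z)$ and $e=e(Z)$. Choose a basis $H_1,\dots,H_t$ of $T(Z)$ whose coefficient matrix with respect to $Z$ is in reduced row echelon form. Each $H_j$ is a combination of its own pivot product and the $e$ non-pivot products. Hence, $T_J$ lies in the span of $e+|J|$ products. For the set $J$ of Proposition~\ref{prop:select}, Proposition~\ref{prop:koszul} gives
\[
e+\frac{2k}{h+1}-1\ge 2k-(2k-1-t)-\sqrt{2k(L+1)}.\qedhere
\]
\end{proof}

\subsection{Selecting few Hankel forms}

\begin{proof}[Proof of Proposition~\ref{prop:select}]
Start with $J=\emptyset$. As long as there is an index $j$ for which the pairing
\[
I_h(T_J)\times P_h\to\F_q,\qquad (G,g)\mapsto H_j(Gg),
\]
has rank $h+1$, add $j$ to $J$. Each step lowers $\dim I_h(T_J)$ by $h+1$, and this dimension starts at $2k-1-h$. The process therefore stops with $|J|\le\frac{2k}{h+1}-1$. At that point, every $j\in\{1,\dots,t\}$ has a non-zero $g_j\in P_h$ with
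\begin{equation}\label{eq:gj}
H_j\bigl(I_h(T_J)\,g_j\bigr)=0.
\end{equation}

The form
\[
\Pi=\prod_{j=1}^h\bigl(X^{q^j}Y-XY^{q^j}\bigr)
\]
has degree $L$. An irreducible form of degree $n$ divides the $j$-th factor whenever $n\mid j$, so it divides $\Pi$ at least $\lfloor h/n\rfloor$ times. Hence, every non-zero form of degree $h$ divides $\Pi$.

Let $G\in I_L(T_J)$. Since $(\Pi/g_j)P_h\subseteq P_L$, we have $G\Pi/g_j\in I_h(T_J)$. Now \eqref{eq:gj} gives $H_j(G\Pi)=0$ for all $j=1,\dots,t$. Multiplication by $\Pi$ thus embeds $I_L(T_J)$ in the common kernel of $H_1,\dots,H_t$, which has dimension $2k-1-t$.
\end{proof}

\subsection{The Koszul flattening}

We use two standard facts about the projective line over an arbitrary field. First, every vector bundle is a direct sum of line bundles $\cO(\ell)$ (Grothendieck's theorem, see \cite{HM82}). Second, $H^0(\cO(n))=P_n$ and $H^1(\cO(-n-2))=P_n^*$, compatibly with multiplication by forms (Serre duality). Here $P_n=0$ for $n<0$.

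\begin{proof}[Proof of Proposition~\ref{prop:koszul}]
Let $s=\dim T$ and $V=F^s$. A basis of $T$ defines a linear map $\psi\colon P_{2k-2}\to V$. We regard it as an element of
\[
V\otimes H^1(\cO(-2k))=\operatorname{Ext}^1(\cO(2k),V\otimes\cO)
\]
and form the corresponding extension
\begin{equation}\label{eq:ext}
0\to V\otimes\cO\to\cE\to\cO(2k)\to0.
\end{equation}
Write $\cE=\bigoplus_{j=0}^s\cO(\ell_j)$. Then $\sum_j\ell_j=2k$. Moreover $\ell_j\ge0$, as neither outer term of \eqref{eq:ext} has a non-zero map to a negative line bundle.

Twist \eqref{eq:ext} by $\cO(-L-2)$. The connecting map $P_{2k-2-L}\to V\otimes P_L^*$ sends $G$ to $g\mapsto\psi(Gg)$, so its kernel is $I_L(T)$. That kernel is also $H^0(\cE(-L-2))$. Hence,
\begin{equation}\label{eq:ann}
\dim I_L(T)=\sum_{j=0}^s(\ell_j-L-1)_+.
\end{equation}

Next, we pass to full exterior algebras. As the quotient in \eqref{eq:ext} has rank one, there is an exact sequence
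\begin{equation}\label{eq:wedge}
0\to\Alt V\otimes\cO\to\Alt\cE\to\Alt V\otimes\cO(2k)\to0.
\end{equation}
Let $\sigma_0,\sigma_1$ split \eqref{eq:ext} on the two standard affine charts, so that the cocycle $\sigma_1-\sigma_0$ represents $\psi$. The maps $\omega\otimes y\mapsto\sigma_j(y)\wedge\omega$ then split \eqref{eq:wedge} on these charts. Thus, the class of \eqref{eq:wedge} is $\omega\mapsto\psi\wedge\omega$. After twisting by $\cO(-k-1)$, the connecting map is the Koszul flattening
\[
\kappa\colon\Alt V\otimes P_{k-1}\to\Alt V\otimes P_{k-1}^*,\qquad \omega\otimes a\mapsto\bigl(b\mapsto\psi(ab)\wedge\omega\bigr),
\]
and its kernel is $H^0((\Alt\cE)(-k-1))$. The bundle $\Alt\cE$ is the sum of the $\cO(\sum_{j\in B}\ell_j)$ over all subsets $B\subseteq\{0,\dots,s\}$. We have $\sum_{j\in B}\ell_j-k=\frac12\sum_j\varepsilon_j\ell_j$, where $\varepsilon_j=1$ for $j\in B$ and $\varepsilon_j=-1$ otherwise. Taking the $\varepsilon_j$ to be independent uniform signs, we obtain
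\begin{equation}\label{eq:kernel}
\dim\ker\kappa=\sum_B\Bigl(\sum_{j\in B}\ell_j-k\Bigr)_+=2^{s-1}\,\mathbb E\Bigl|\sum_j\varepsilon_j\ell_j\Bigr|.
\end{equation}

We now bound the rank of $\kappa$. By assumption, $\psi(ab)=\sum_{j=1}^nu_j(z)v_j(z)w_j$ with linear forms $u_j,v_j$ on $\cX$ and vectors $w_j\in V$. Polarising gives, in any characteristic,
\[
\psi(ab'+a'b)=\sum_{j=1}^n\bigl(u_j(z)v_j(z')+v_j(z)u_j(z')\bigr)w_j.
\]
Consider the map $\Alt V\otimes\cX\to\Alt V\otimes\cX^*$ which sends $\omega\otimes z$ to $z'\mapsto\psi(ab'+a'b)\wedge\omega$. It consists of two copies of $\kappa$. It is also a sum of $2n$ maps of rank at most $2^{s-1}$, because $\omega\mapsto w\wedge\omega$ has rank $2^{s-1}$ for $w\ne0$. Hence, $2^sk-\dim\ker\kappa\le2^{s-1}n$. By \eqref{eq:kernel},
\[
n\ge2k-\mathbb E\Bigl|\sum_j\varepsilon_j\ell_j\Bigr|.
\]
Finally, put $\ell_j'=\min\{\ell_j,L+1\}$. By \eqref{eq:ann} and the Cauchy--Schwarz inequality,
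\[
\mathbb E\Bigl|\sum_j\varepsilon_j\ell_j\Bigr|\le\sum_j(\ell_j-\ell_j')+\Bigl(\sum_j\ell_j'^{\,2}\Bigr)^{1/2}\le\dim I_L(T)+\sqrt{2k(L+1)}.\qedhere
\]
\end{proof}

\section{Small systems}\label{sec:few}

Let $\nu_q(e)$ be the largest number of pairwise non-proportional irreducible forms in $\F_q[X,Y]$ whose degrees $n_j$ satisfy $n_j\le q/2+1$ and $\sum_j(n_j-1)\le e$.

\begin{theorem}\label{thm:few}
Every system $Z$ over $\F_q$ with $e(Z)\le k-3$ satisfies $t(Z)\le e(Z)+\nu_q(e(Z))$.
\end{theorem}

\subsection{Blocks}

For a non-zero form $f$ of degree $m<k$, let $\cH_f$ be the space of $H\in\cH$ which vanish on $fP_{2k-2-m}$. It has dimension $m$. For a system $S$, put
\[
\cN(S)=\{a\in P_{k-1}:H(aP_{k-1})=0\text{ for all }H\in T(S)\},\qquad m(S)=k-\dim\cN(S).
\]
We recall a classical fact about Hankel matrices.

\begin{lemma}\label{lem:apolar}
If $m(S)<k$, there is a form $f_S$ of degree $m(S)$ with $\cN(S)=f_SP_{k-1-m(S)}$ and $T(S)\subseteq\cH_{f_S}$. In particular, $t(S)\le m(S)$.
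\end{lemma}

\begin{proof}
A non-zero $a\in P_{k-1}$ lies in $\cN(S)$ exactly when $T(S)\subseteq\cH_a$. Choose $f$ of least degree with $T(S)\subseteq\cH_f$. For non-zero $a\in\cN(S)$, the ideals $(f,a)$ and $(\gcd(f,a))$ agree in degree $2k-2\ge\deg f+\deg a$. Thus $T(S)\subseteq\cH_{\gcd(f,a)}$, and $f\mid a$ by minimality. Conversely, all multiples of $f$ in $P_{k-1}$ lie in $\cN(S)$.
\end{proof}

Let $\cX_S\subseteq\cX$ be the common kernel of all factors of the products in $S$, and let $\lambda(S)$ be its codimension. If $(a,b)\in\cX_S$ and $H\in T(S)$, polarising gives $H(ab'+a'b)=0$ for all $a',b'$. Hence,
\begin{equation}\label{eq:lambda}
\cX_S\subseteq\cN(S)\oplus\cN(S)\qquad\text{and}\qquad 2m(S)\le\lambda(S).
\end{equation}

A non-empty system $Z$ is a \emph{block} if it has no partition into non-empty sets $S_1,S_2$ with $T(Z)=T(S_1)\oplus T(S_2)$. A block is \emph{tight} if $e(Z)\le k-3$ and $t(Z)=e(Z)+1$. Theorem~\ref{thm:few} follows from the next two propositions.

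\begin{prop}\label{prop:block}
Over any field, a block $Z$ with $e(Z)\le k-3$ satisfies $t(Z)\le m(Z)\le e(Z)+1$. If $Z$ is tight, then $T(Z)=\cH_{f_Z}$ and $\cX_Z=\cN(Z)\oplus\cN(Z)$, and $\lambda(S)\ge|S|+1$ for all non-empty $S\subseteq Z$.
\end{prop}

\begin{prop}\label{prop:tight}
If $Z$ is a tight block over $\F_q$, then $f_Z$ has an irreducible factor of degree at most $q/2+1$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:few}]
Partition $Z$ into blocks $Z_j$ with $T(Z)=\bigoplus_jT(Z_j)$. Both $t$ and $e$ are additive over this partition. By Proposition~\ref{prop:block}, $t(Z)-e(Z)$ is at most the number of tight blocks. The forms $f_{Z_j}$ of the tight blocks are pairwise coprime, because a common factor $g$ would put $\cH_g$ in two of the summands. By Proposition~\ref{prop:tight}, each has an irreducible factor of degree $n_j\le q/2+1$, and $n_j-1\le m(Z_j)-1=e(Z_j)$. So there are at most $\nu_q(e(Z))$ tight blocks.
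\end{proof}

\subsection{Growing a block}

We track the quantity $\varphi(S)=\lambda(S)-m(S)-e(S)$.

\begin{lemma}\label{lem:ear}
Let $S$ be a non-empty proper subset of a block $Z$. There is a set $S\subsetneq S'\subseteq Z$ with the following properties, where $s=|S'\setminus S|$:
\begin{enumerate}[label=(\roman*)]
\item $e(S')=e(S)+s-1$; and
\item if $m(S')<k$, then $\varphi(S')\le\varphi(S)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write each $H\in T(Z)$ as $Q_0+Q_1$ with $Q_0\in\Span S$ and $Q_1\in\Span(Z\setminus S)$. Since $Z$ is a block, some $H$ has $Q_0\notin\cH$. Fix such an $H$ for which $Q_1$ involves the fewest products, and add these $s\ge1$ products to $S$ to form $S'$.

Let $H'\in T(S')$. After subtracting a multiple of $H$, its part $Q_1'$ involves fewer than $s$ products. By minimality, $Q_0'\in\cH$, and hence $Q_1'\in\cH$. If $Q_1'\ne0$, then subtracting a suitable multiple of $Q_1'$ from $H$ contradicts minimality. Thus $T(S')=T(S)\oplus FH$, which proves (i).

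Now suppose $m(S')<k$. As $\cN(S')\subseteq\cN(S)$, we can write $f_{S'}=fg$ with $f=f_S$. Put $\mu=\deg g$ and $\Delta=\lambda(S')-\lambda(S)$. By (i), we have to show that $\Delta<\mu+s$. Extending $F$ and changing the coordinates $X,Y$ affects neither these numbers nor the condition $Q_0\notin\cH$. We may therefore assume $Y\nmid fg$ and set $(X,Y)=(x,1)$. Then $H$ factors through $R=F[x]/(fg)$. By \eqref{eq:lambda}, the image of $\cX_S$ in $R\oplus R$ lies in $fR\oplus fR$, a space of dimension $2\mu$.

Write $Q_1=\sum_{j=1}^su_jv_j$, absorbing the non-zero coefficients into the factors. Let
\[
\iota=(u_1,v_1,\dots,u_s,v_s)\colon\cX\to F^{2s},\qquad W=\iota(\cX_S).
\]
Then $\dim W=\Delta$. Equip $F^{2s}$ with the polar form $\langle\cdot,\cdot\rangle$ of $\sum_jy_{2j-1}y_{2j}$, which is non-degenerate in every characteristic. Let $\beta(z,z')=H(ab'+a'b)$ be the polar form of $H$. Since $Q_0$ is invariant under translation by $\cX_S$, we have
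\begin{equation}\label{eq:polar}
Q_1(z)=H(z)\quad\text{and}\quad\langle\iota z,\iota z'\rangle=\beta(z,z')\qquad\text{for }z\in\cX_S,\ z'\in\cX.
\end{equation}
Consequently,
\[
2\Delta-2s\le\Delta-\dim(W\cap W^\perp)=\operatorname{rank}(\beta|_{\cX_S})\le2\mu.
\]

Assume for a contradiction that $\Delta\ge\mu+s$. Then both inequalities are equalities. The first gives $W^\perp\subseteq W$. The second shows that $\cX_S$ maps onto $fR\oplus fR$ and that $\beta$ is non-degenerate on that space. An element of $fR\cap gR$ annihilates $fR$, so it is zero by non-degeneracy. Hence, $R=fR\oplus gR$. Let $H_0\in\cH$ be the composite of the projection $R\to gR$ with $H$. We claim that $Q_0=H_0$, which contradicts $Q_0\notin\cH$.

Both quadratic forms are invariant under translation by $\cX_S$. It therefore suffices to compare them at a point $z$ whose image lies in $gR\oplus gR$. For such a point, $\beta(\cX_S,z)=0$, so $\iota z\in W^\perp\subseteq W$. Choose $z_0\in\cX_S$ with $\iota z_0=\iota z$. By \eqref{eq:polar}, also $\beta(\cX_S,z_0)=0$. By non-degeneracy, $z_0$ maps to zero in $R\oplus R$. Thus $Q_1(z)=Q_1(z_0)=H(z_0)=0$, and $Q_0(z)=H(z)=H_0(z)$, as claimed.
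\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:block}]
A set $S$ consisting of one product has $\lambda(S)\le2$, and either $e(S)=1$ or $m(S)\ge1$. So $\varphi(S)\le1$.

Suppose that a non-empty $S\subsetneq Z$ has $\varphi(S)\le1$. By \eqref{eq:lambda}, $m(S)\le e(S)+1$, and hence $\lambda(S)\le2e(S)+2$. For the set $S'$ of Lemma~\ref{lem:ear}, we get
\[
2m(S')\le\lambda(S)+2s\le2e(S')+4\le2k-2.
\]
Part (ii) of the lemma thus applies and gives $\varphi(S')\le1$. By induction, $\varphi(Z)\le1$. Hence $m(Z)\le e(Z)+1<k$, and Lemma~\ref{lem:apolar} gives $t(Z)\le m(Z)$.

If $Z$ is tight, then $t(Z)=m(Z)=e(Z)+1$. This forces $T(Z)=\cH_{f_Z}$, $\lambda(Z)=2m(Z)$, and $\varphi(Z)=1$. In particular, the inclusion in \eqref{eq:lambda} is an equality for $Z$. All subsets of $Z$ have $m<k$. Starting from any non-empty $S\subseteq Z$, repeated use of Lemma~\ref{lem:ear} therefore gives $\varphi(S)\ge\varphi(Z)=1$. It follows that $\lambda(S)\ge t(S)+e(S)+1=|S|+1$.
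\end{proof}

\subsection{Tight blocks}

We need two published results.
\begin{enumerate}[label=(\Alph*)]
\item If the coordinates of the multiplication of $\F_{q^m}$ over $\F_q$ lie in the span of $2m-1$ products of linear forms, then $m\le q/2+1$. For bilinear algorithms this is due to Winograd \cite{Win79} and de Groote \cite{dG83}. Feig \cite{Fei81} reduced the general case to the bilinear one.
\item Let $(B_j)_{j\in Z}$ be a finite family of finite subsets of a vector space. If
\[
\dim\Span\bigcup_{j\in S}B_j\ge|S|-|Z|+\rho\qquad\text{for all }S\subseteq Z,
\]
then one can choose $\rho$ linearly independent vectors from sets $B_j$ with distinct indices. This is the defect form of Rado's theorem \cite{Per69}.
\end{enumerate}
The passage to a quotient algebra below is modelled on Alder and Strassen \cite{AS81}.

\begin{proof}[Proof of Proposition~\ref{prop:tight}]
We use induction on $m=m(Z)\ge1$. Note that $|Z|=2m-1$. If $Y\mid f_Z$, we are done. Otherwise, put $R=\F_q[x]/(f_Z(x,1))$. By Proposition~\ref{prop:block}, the factors of the products in $Z$ are linear forms on $R\oplus R$, and $\Span Z$ contains the coordinates of the multiplication of $R$. If $f_Z$ is irreducible, the claim is (A).

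Otherwise, write $f_Z=f_1f_2$ with $0<n=\deg f_2<m$. The ideal $I=f_1R$ has dimension $n$. For non-empty $S\subseteq Z$, the restrictions to $I\oplus I$ of the factors occurring in $S$ span a space of dimension at least
\[
\lambda(S)-2(m-n)\ge|S|-|Z|+2n.
\]
For $S=\emptyset$, the right-hand side is negative. By (B), there are $2n$ factors, taken from distinct products, which are independent on $I\oplus I$. Their common kernel is a complement of $I\oplus I$ in $R\oplus R$. Let $\sigma$ be the projection onto this complement along $I\oplus I$.

Composing with $\sigma$ kills $2n$ of the products and fixes every form in $\cH_{f_1}$. We obtain a system $Z_1$ of at most $2(m-n)-1$ products with $t(Z_1)\ge m-n$. Thus $e(Z_1)<t(Z_1)$ and $e(Z_1)\le m-n-1\le k-3$. By Proposition~\ref{prop:block}, a partition of $Z_1$ into blocks contains a tight block $Z'$. Its factors vanish on pairs of multiples of $f_1$, so \eqref{eq:lambda} and Lemma~\ref{lem:apolar} give $f_{Z'}\mid f_1$. The induction hypothesis applied to $Z'$ finishes the proof.
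\end{proof}

\section{Divisions and multiplications}\label{sec:div}

\subsection{The lower bounds}

Parts (a) and (b) of Theorem~\ref{thm:main} are special cases of the following statement.

\begin{theorem}\label{thm:general}
Let $A$ be a principal ideal domain and $p\in A$ a prime with $|A/pA|=q<\infty$. Every algorithm of order $k$ over $A$ with $r=2k-1+e$ multiplications satisfies
\[
r+d_p\ge4k-(2+o(1))\frac{k}{\log_qk},
\]
where the term $o(1)$ depends only on $q$ and $k$. If $r\le3k-4$, then $d_p\ge2k-1-e-\nu_q(e)$.
\end{theorem}

\begin{proof}
The system $Z$ of Lemma~\ref{lem:reduce} satisfies $r+d_p\ge4k-2+e(Z)-t(Z)$. By Theorem~\ref{thm:any},
\begin{equation}\label{eq:explicit}
r+d_p\ge4k-\frac{2k}{h+1}-\sqrt{2k(L+1)}.
\end{equation}
Take $h=\lfloor\log_qk-3\log_q\log_qk\rfloor$. Then $L\le3q^h\le3k/(\log_qk)^3$, which gives the first claim. If $r\le3k-4$, then $e(Z)\le e\le k-3$. The second claim now follows from Theorem~\ref{thm:few}, as $\nu_q$ is non-decreasing.
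\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a) and (b)]
For non-trivial divisions, take $p=2+i$, so that $q=5$. Up to scalars, there are $6$, $10$, and $40$ irreducible forms of degree $1$, $2$, and $3$ over $\F_5$. Choosing the smallest degrees first gives
\[
\nu_5(e)=\min\{e+6,\ \lfloor e/2\rfloor+11,\ 56\}.
\]
For divisions by non-units, take $p=1+i$, so that $q=2$ and $\nu_2(e)=\min\{e+3,4\}$.
\end{proof}

\begin{remark}
Over $\Z$, the prime $3$ gives $\nu_3(e)=\min\{e+4,7\}$. Hence, a rational algorithm with $r\le3k-4$ needs at least $2k-1-\min\{2e+4,e+7\}$ non-trivial divisions. For $e=0$, this is the bound $2k-5$ of \cite{NSS26}.
\end{remark}

\subsection{An upper bound}

We use the Chinese remainder theorem with moduli that are chosen for all primes at once. Let $\mathcal P$ be the set of odd Gaussian primes or the set of all Gaussian primes, according to which divisions are counted.

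\begin{lemma}\label{lem:moduli}
Let $n_1,\dots,n_s$ be positive integers with sum $\tau\le2k-2$. Suppose that modulo each $p\in\mathcal P$ there are pairwise coprime monic polynomials of degrees $n_2,\dots,n_s$. Extend the list by ones to a list $n_1,\dots,n_{s'}$ with sum $2k-1$. Then there are monic $f_j\in\Z[i][x]$ of degree $n_j$, for $2\le j\le s'$, such that the linear map
\begin{equation}\label{eq:crt}
c\mapsto(\text{top $n_1$ coefficients of $c$},\ c\bmod f_2,\ \dots,\ c\bmod f_{s'})
\end{equation}
on polynomials of degree at most $2k-2$ is non-singular and has rank at least $\tau$ modulo every $p\in\mathcal P$.
\end{lemma}

\begin{proof}
Over any field, the rank of \eqref{eq:crt} is $n_1+\deg\operatorname{lcm}(f_2,\dots,f_{s'})$. Call $p\in\mathcal P$ \emph{small} if its norm is at most $2k$, and \emph{large} otherwise. At the small primes, we prescribe pairwise coprime residues for $f_2,\dots,f_s$, which gives rank at least $\tau$.

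We choose the $f_j$ one after another and maintain two properties. They are pairwise coprime over $\mathbb Q(i)$, and modulo each large prime the degree of their least common multiple is at least the sum of their degrees minus one. At the end, the rank modulo a large prime is then at least $2k-2\ge\tau$.

Let $\Phi$ be the product of the polynomials chosen so far. Choose a monic $g$ of the next degree $n_j$, with any prescribed residues, such that the divided difference $g[\alpha,\beta]$ is non-zero for all roots $\alpha,\beta$ of $\Phi$. Here $g[\alpha,\alpha]=g'(\alpha)$. This is automatic for $n_j=1$, and for $n_j\ge2$ it excludes only finitely many values of the coefficient of $x$. The product $\delta=\prod_{\alpha,\beta}g[\alpha,\beta]$ is a non-zero Gaussian integer. Modulo a prime not dividing $\delta$, we have $\deg\gcd(g+\gamma,\Phi)\le1$ for every constant $\gamma$.

Only finitely many large primes divide $\delta$ or a resultant of two earlier polynomials. At each of them, we choose the residue of $\gamma$ so that $g+\gamma$ is coprime to $\Phi$. This is possible since at most $\deg\Phi<2k$ residues are excluded. We also require $\gamma\equiv0$ at the small primes, and we avoid the finitely many $\gamma$ for which $g+\gamma$ and $\Phi$ share a complex root. Then $f_j=g+\gamma$ preserves both properties.
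\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(c)]
We first count non-trivial divisions. Let $s=\nu_5(e)$ and start from the degrees $n_1\le\dots\le n_s$ of the $s$ smallest irreducible forms over $\F_5$. As $e\le102$, we have $0\le e-\sum_j(n_j-1)\le12$. Raise some of the six degrees equal to $1$ to $2$ or $3$, so that $\sum_j(n_j-1)=e$. Then $\tau=e+\nu_5(e)$, and $\tau\le2k-2$ by assumption. Every odd Gaussian prime has norm at least $5$. The hypothesis of Lemma~\ref{lem:moduli} is therefore met by powers of five distinct linear polynomials, at most $10$ irreducible quadratics, and at most $40$ irreducible cubics.

Reduce $a$ and $b$ modulo each $f_j$, and also take their top $n_1$ coefficients. Multiply each resulting pair with $2n_j-1$ multiplications. For $n_j=2$, use Karatsuba's formula, which has no division. For $n_j=3$, use the points $0,\pm1,i,\infty$, for which interpolation divides only by $2$ \cite[\S5.4]{SS26}. This computes the image of $c=ab$ under \eqref{eq:crt} with $\sum_{j\le s'}(2n_j-1)=2k-1+e$ multiplications.

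As in \cite[\S6.4]{SS26}, we invert \eqref{eq:crt} through its Smith normal form, with one division per elementary divisor. By Lemma~\ref{lem:moduli}, no prime in $\mathcal P$ divides the first $\tau$ elementary divisors. So at most $2k-1-\tau$ divisions are non-trivial.

To count all divisions by non-units for $e\le4$, start instead from the $\nu_2(e)$ smallest irreducible forms over $\F_2$, and raise at most three degrees from $1$ to $2$. Only Karatsuba's formula is needed, and the same argument applies.
\end{proof}

\subsection{Finite fields}

\begin{proof}[Proof of Theorem~\ref{thm:fields}]
Put $k=n+1$. An optimal set of products is a system $Z$ with $t(Z)=2n+1$ and $M_q(n)=2n+1+e(Z)$. Theorem~\ref{thm:any} gives \eqref{eq:explicit} with $M_q(n)$ on the left, and the same choice of $h$ proves (a).

Suppose $M_q(n)\le3n-\lfloor q/2\rfloor$. Then $e(Z)\le n-1-\lfloor q/2\rfloor\le k-3$. Since $\nu_q(e)\le q+1+e$, Theorem~\ref{thm:few} gives $t(Z)\le2e(Z)+q+1\le2n$, a contradiction.

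For $q/2<n\le q^2/2$, there are $2\lfloor q/2\rfloor+1$ linear and $n-\lfloor q/2\rfloor$ irreducible quadratic forms that are pairwise coprime. Their degrees sum to $2n+1$. The usual Chinese remainder algorithm spends one multiplication on each linear modulus and three on each quadratic one, for a total of $3n+1-\lfloor q/2\rfloor$.
\end{proof}

\section{Discussion}\label{sec:disc}

For large $k$, the minimum of $r+d$ over all Gaussian algorithms lies between $4k-O(k/\log k)$ and $4k-58$. We do not know whether it equals $4k-58$; we have proved this only among algorithms with $r\le3k-4$. That hypothesis cannot simply be dropped from Theorem~\ref{thm:general}. For $k=4$, two levels of Karatsuba use $9=3k-3$ multiplications and no division, whereas the bound for $q=2$ would demand $r+d_p\ge10$.

We also leave open the exact number of divisions for a general value of $r$. In addition, the argument of \S\ref{sec:any} cannot give a constant larger than $4$, so the true growth of $M_q(n)$ for a fixed small $q$ remains undetermined.

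Finally, some integrality condition on multiplications is necessary. Without it, one could divide the $k$ coefficients of $a$ by the common denominator of the interpolation matrix and reach $r+d\le3k-1$. The recursive calls would then receive fractions.

\begin{thebibliography}{BDEZ12}

\bibitem[AS81]{AS81} A.~Alder and V.~Strassen. On the algorithmic complexity of associative algebras. \emph{Theoret. Comput. Sci.}, 15:201--211, 1981.

\bibitem[BD80]{BD80} M.~R. Brown and D.~P. Dobkin. An improved lower bound on polynomial multiplication. \emph{IEEE Trans. Comput.}, 29:337--340, 1980.

\bibitem[BDEZ12]{BDEZ12} R.~Barbulescu, J.~Detrey, N.~Estibals, and P.~Zimmermann. Finding optimal formulae for bilinear maps. In \emph{Arithmetic of Finite Fields (WAIFI)}, 2012.

\bibitem[BK06]{BK06} N.~H. Bshouty and M.~Kaminski. Polynomial multiplication over finite fields: from quadratic to straight-line complexity. \emph{Comput. Complexity}, 15:252--262, 2006.

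\bibitem[BZ07]{BZ07} M.~Bodrato and A.~Zanoni. Integer and polynomial multiplication: towards optimal Toom--Cook matrices. In \emph{ISSAC}, pages 17--24, 2007.

\bibitem[dG83]{dG83} H.~F. de Groote. Characterization of division algebras of minimal rank and the structure of their algorithm varieties. \emph{SIAM J. Comput.}, 12:101--117, 1983.

\bibitem[Fei81]{Fei81} E.~Feig. On systems of bilinear forms whose minimal division-free algorithms are all bilinear. \emph{J. Algorithms}, 2:261--281, 1981.

\bibitem[HM82]{HM82} M.~Hazewinkel and C.~F. Martin. A short elementary proof of Grothendieck's theorem on algebraic vectorbundles over the projective line. \emph{J. Pure Appl. Algebra}, 25:207--211, 1982.

\bibitem[Kam05]{Kam05} M.~Kaminski. A lower bound on the complexity of polynomial multiplication over finite fields. \emph{SIAM J. Comput.}, 34:960--992, 2005.

\bibitem[KB89]{KB89} M.~Kaminski and N.~H. Bshouty. Multiplicative complexity of polynomial multiplication over finite fields. \emph{J. ACM}, 36:150--170, 1989.

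\bibitem[Lan14]{Lan14} J.~M. Landsberg. New lower bounds for the rank of matrix multiplication. \emph{SIAM J. Comput.}, 43:144--149, 2014.

\bibitem[Lan15]{Lan15} J.~M. Landsberg. Nontriviality of equations and explicit tensors in $\mathbb C^m\otimes\mathbb C^m\otimes\mathbb C^m$ of border rank at least $2m-2$. \emph{J. Pure Appl. Algebra}, 219:3677--3684, 2015.

\bibitem[Li26]{Li26} J.~Li. Rank and border rank additivity of complex tensors with a Hankel summand. arXiv:2610.24982, 2026.

\bibitem[LO15]{LO15} J.~M. Landsberg and G.~Ottaviani. New lower bounds for the border rank of matrix multiplication. \emph{Theory Comput.}, 11:285--298, 2015.

\bibitem[LP23]{LP23} B.~Lovitz and F.~Petrov. A generalization of Kruskal's theorem on tensor decomposition. \emph{Forum Math. Sigma}, 11, 2023.

\bibitem[NSS26]{NSS26} R.~Nissim, O.~Schwartz, and Y.~Spiizer. The division barrier: optimal bounds and structural limits in Toom--Cook interpolation. In \emph{SODA}, 2026.

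\bibitem[Per69]{Per69} H.~Perfect. A generalization of Rado's theorem on independent transversals. \emph{Proc. Cambridge Philos. Soc.}, 66:513--515, 1969.

\bibitem[Ran12]{Ran12} H.~Randriambololona. Bilinear complexity of algebras and the Chudnovsky--Chudnovsky interpolation method. \emph{J. Complexity}, 28:489--517, 2012.

\bibitem[Spi26]{Spi26} Y.~Spiizer. Partial homogenization and the structure of optimal algebraic algorithms. arXiv:2611.23622, 2026.

\bibitem[SS26]{SS26} Y.~Spiizer and R.~S. Steiner. Long rational and Gau{\ss}ian integer multiplication. arXiv:2611.18028, 2026.

\bibitem[Str73]{Str73} V.~Strassen. Vermeidung von Divisionen. \emph{J. Reine Angew. Math.}, 264:184--202, 1973.

\bibitem[Wan26]{Wan26} C.~Wang. Automated lower bounds for bilinear complexity over finite fields. arXiv:2603.07280, 2026.

\bibitem[Win79]{Win79} S.~Winograd. On multiplication in algebraic extension fields. \emph{Theoret. Comput. Sci.}, 8:359--377, 1979.

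\end{thebibliography}

\end{document}
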